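\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\tdual}{{\mathfrak t}^*}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\TM}{\mathrm{T}M}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tx}{\tilde x}
\newcommand{\hS}{\hat S}

\title{Petrie's conjecture and the Sylvester--Gallai theorem}
\author{Claude}
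\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Quantization of cohomology projective spaces}
Let $M$ be a closed smooth manifold of dimension $2n$ with the integral
cohomology ring of the complex projective space $\PP^n$:
\[ H^*(M;\Z)=\Z[x]/(x^{n+1}),\qquad \deg x=2.\]
We call such an $M$ a {\em cohomology projective space}. We orient it
by $x^n$, and write $\CL$ for the line bundle with first Chern class
$x$. Wu's formula gives $w_2(M)\equiv(n+1)x \bmod 2$, so $M$ has a
$\mathrm{Spin}^c$-structure with determinant $\CL^{n+1}$. The index
$Q(M,\CL^k)$ of the associated Dirac operator, twisted by $\CL^k$, is a
virtual vector space, the quantization of $(M,\CL^k)$. Its dimension is
the polynomial
\begin{equation}\label{hilbert}
 \dim Q(M,\CL^k)=\int_M e^{kx+(n+1)x/2}\,\hat A(M).
\end{equation}
This polynomial and the total Pontryagin class $p(M)$ determine each
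other. For $M=\PP^n$ they are $\binom{n+k}{n}$ and $(1+x^2)^{n+1}$.

They are not determined by the homotopy type: for every $n\geq3$,
infinitely many different Pontryagin classes occur among manifolds
homotopy equivalent to $\PP^n$ \cite{MY,Hs}. In 1972, Petrie \cite{P1}
conjectured that such a manifold can carry a nontrivial smooth circle
action only if $p(M)=(1+x^2)^{n+1}$.

Suppose then that a torus $T$ acts smoothly and effectively on $M$. We
fix the following notation.
\begin{itemize}
\item $\Lambda\subset\tdual$ is the weight lattice of $T$. For
  $w\in\Lambda$, we write $e^w$ for the corresponding character and
  $\C_w$ for the corresponding representation. $R(T)$ is the ring of
  virtual characters.
\item We choose a lift of the action to $\CL$, which exists since
  $H^1(M;\Z)=0$ \cite{HY}, and denote by $\tx$ the equivariant first
  Chern class of $\CL$.
\item A weight $a\in\Lambda$ is a {\em node} if it is the weight of the
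  fiber of $\CL$ at some fixed point. The fixed points with weight $a$
  form a connected manifold $F_a$ (see \S\ref{sec:nodes}), whose
  dimension we denote by $2n_a$.
\item $[a_0,\dots,a_n]$ is the list of the nodes, with $a$ repeated
  $n_a+1$ times.
\item $\chi_{\CL^k}$ is the character of $Q(M,\CL^k)$. To define it, we
  lift the action (of a finite cover of $T$, if necessary) to the
  $\mathrm{Spin}^c$-structure, in such a way that the determinant has
  equivariant Chern class $\sum_i(\tx-a_i)$.
\end{itemize}

\begin{example}\label{linear}
Let $V=\C_{a_0}\oplus\dots\oplus\C_{a_n}$, let $M=\PP(V^*)$, and
$\CL=\mathcal O(1)$. We call this the {\em linear model} with nodes
$a_i$. The weights normal to $F_a$ are the differences $a-a_i\neq0$.
For $k\geq0$ we have $Q(M,\CL^k)=\Sym^kV$, whose character is
\[ h_k=\sum_{k_0+\dots+k_n=k,\ k_i\geq0}e^{k_0a_0+\dots+k_na_n}.\]
The multiplicity of $\lambda$ in $h_k$ is the value at $(k,\lambda)$ of
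the partition function of the vectors $(1,a_i)$.
\end{example}

\subsection{Actions of a torus of rank four}
We prove that Petrie's conjecture holds, in every dimension, as soon as
the torus has rank four.

\begin{theorem}\label{main}
Let $M$ be a cohomology projective space of dimension $2n$, on which a
torus $T$ of rank at least $4$ acts smoothly and effectively. Then
\begin{itemize}
\item $p(M)=(1+x^2)^{n+1}$, or equivalently
  $\dim Q(M,\CL^k)=\binom{n+k}{n}$, and
\item there is a $\psi\in R(T)$ with $\psi(1)=1$ such that
  $\chi_{\CL^k}=\psi\cdot h_k$ for all $k\geq0$.
\end{itemize}
\end{theorem}

No assumption is made on the fixed point set or on the stabilizers, and
$M$ need not be almost complex. The factor $\psi$ is an explicit product
of cyclotomic polynomials, given in \eqref{psi}.

\begin{corollary}\label{symmetry}
If $M$ is a cohomology projective space with $p(M)\neq(1+x^2)^{n+1}$,
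then every compact Lie group acting smoothly and effectively on $M$ has
rank at most $3$ and dimension at most $21$. For each $n$, these bounds
hold for all closed smooth manifolds homotopy equivalent to $\PP^n$,
with finitely many exceptions up to diffeomorphism.
\end{corollary}

The integral cohomology cannot be replaced by the rational one, however
large the torus.

\begin{example}\label{quadric}
A smooth quadric of complex dimension $n=2m-1\geq3$ has the rational
cohomology ring of $\PP^n$, and a torus of rank $m$ acts on it
effectively. Its Pontryagin class is $(1+x^2)^{n+2}/(1+4x^2)$, where $x$
is the hyperplane class. The nodes are
$\pm\varepsilon_1,\dots,\pm\varepsilon_m$. At the node $a$, the weights
are those of the linear model, except that $2a$ is replaced by $a$.
\end{example}

\begin{remark}
We do not prove the full conjecture, which concerns the circle. Our
argument leaves the ranks $1$, $2$ and $3$ open. The hypothesis on the
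rank is used only in Lemma \ref{splitting}.
\end{remark}

\subsection{The ideas of the proof}
At each node $a$, we subtract the weights of the linear model from the
tangent weights of $M$, and obtain a function $d_a:\tdual\to\Z$ with
finite support. Smith theory shows that $d_a$ is invisible to subgroups
of prime power order. It says nothing about a cyclic group of order $6$,
and indeed $d_a$ need not vanish (Example \ref{exotic}). We show instead
that $d_a$ {\em does not depend on $a$}.

The basic relation between two nodes is that $d_a$ and $d_b$ have the
same sums along all lines parallel to $b-a$. This is hard to use,
because many weights may lie on one such line. On the other hand,
$d_a(w)$ can be nonzero only if the line $a+\R w$ contains at least
three nodes. This brings in the Sylvester--Gallai theorem. When the rank
is at least $4$, that theorem places any line $\ell$ through two nodes
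in a three-dimensional affine space whose nodes lie on just two planes
through $\ell$. There the sums can be inverted, and an arithmetic
argument shows that $d_a(w)$, for $w$ parallel to $\ell$, is the same at
all nodes of $\ell$ (Proposition \ref{line}).

To compare two different parallel lines, we work in the plane which they
span, and study the triples $(a,b,w)$ with $d_a(w)\neq d_b(w)$ for which
$w$ and $b-a$ span the largest area. Convexity shows that no such triple
exists (Proposition \ref{plane}). Finally, the same pairs of planes
control the characteristic classes along the fixed components of
positive dimension.

\subsection{Comments on Petrie's conjecture}
The conjecture was proved for $n=3$ by Dejter \cite{Dej} and for $n=4$
by James \cite{Ja}. It is also known for circle actions with two, three
or four fixed components \cite{Wa,TW,Ma}. Hattori \cite{Ha} proved it
when the weights are those of a linear action, and Dessai \cite{Des}
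obtained results on the first Pontryagin class for actions of
$\mathrm{Pin}(2)$. A symplectic variant was introduced by Tolman
\cite{To}.

For a torus of rank $r$, Petrie \cite{P3} settled the case $r=n$. The
strongest earlier result known to us is due to Dessai and Wilking
\cite{DW}, and requires $2n<8r-4$. The rank thus had to grow linearly
with the dimension; for $r=4$, their theorem covers $n\leq13$.

Szenes and Vergne \cite{SV} study the function
$k\mapsto\dim Q(M,\CL^k)^G$ by means of partition functions, and of the
affine subspaces of $\tdual$ attached to the fixed sets of subtori. We
start from the same arrangement of subspaces, and ask what its incidence
geometry says about the quantization. Theorem \ref{main} shows that for
a cohomology projective space it forces a single partition function, up
to the factor $\psi$.

The facts collected in \S\ref{sec:fixed} and \S\ref{sec:positivity} are
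classical, and we include proofs for convenience. They go back to Su
\cite{Su}, Bredon \cite{Br} and Petrie \cite{P1}, to whom the cyclotomic
factors are due; the relation between two nodes is a congruence of the
type found by Chang and Skjelbred \cite{CS}. Higher-dimensional forms of
the Sylvester--Gallai theorem were studied by Motzkin \cite{Mo}. The
idea that a torus of bounded rank can replace one of growing rank, by
way of a splitting of suitable fixed sets, is that of Kennard, Wiemeler
and Wilking \cite{KWW} in positive curvature. We do not use their
splitting theorem.

\subsection{Contents of the paper}
In \S\ref{sec:fixed} we define the functions $d_a$ and establish their
elementary properties. We prove that they are constant along lines in
\S\ref{sec:line}, and that they all coincide in \S\ref{sec:plane}.
Theorem \ref{main} and Corollary \ref{symmetry} are deduced in
\S\ref{sec:main}. The proof of one inequality, Proposition
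\ref{positive}, is postponed to \S\ref{sec:positivity}, and
\S\ref{sec:notation} lists the notation.

\section{Fixed points and a virtual character}
\label{sec:fixed}

In this section the rank of $T$ is arbitrary.

\subsection{The nodes}\label{sec:nodes}
The Euler characteristic of a closed $T$-manifold equals that of its
fixed set, so there is at least one node. For a closed subgroup
$\Gamma\subset T$ and a node $a$, let $M(\Gamma,a)$ be the set of points
$q\in M^\Gamma$ at which $\Gamma$ acts on $\CL_q$ by the restriction of
$e^a$. In particular, $F_a=M(T,a)$.

We use two theorems of Smith theory for smooth actions on closed
manifolds \cite[Chapter III]{Br}. The fixed set of a torus acting on an
integral cohomology sphere is empty or an integral cohomology sphere.
The fixed set of a finite $p$-group acting on a mod $p$ cohomology
sphere is empty or a mod $p$ cohomology sphere.

\begin{proposition}\label{smith}
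Assume that $\Gamma$ is connected, and let $\K=\Q$; or assume that the
group of components of $\Gamma$ is a $p$-group, and let
$\K=\mathbb F_p$. Then $M(\Gamma,a)$ is a connected orientable manifold
of even dimension $2m$, and its cohomology ring over $\K$ is
$\K[x]/(x^{m+1})$. Moreover,
\begin{equation}\label{count}
 m+1=\sum_b(n_b+1),
\end{equation}
where $b$ runs over the nodes such that $e^b=e^a$ on $\Gamma$.
\end{proposition}

\begin{proof}
By the Gysin sequence, the unit circle bundle $\Sigma$ of $\CL$ is an
integral cohomology sphere. The group $T\times\mathrm U(1)$ acts on it.
The preimage of $M(\Gamma,a)$ in $\Sigma$ is the fixed set of the
subgroup $\{(t,e^{-a}(t));\ t\in\Gamma\}\cong\Gamma$, and so it is a
cohomology sphere over $\K$. It carries a free circle action, hence has
Euler characteristic zero, and its top cohomology is in an odd degree
$2m+1$. The Gysin sequence now shows that $M(\Gamma,a)$ is connected,
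with cohomology ring $\K[x]/(x^{m+1})$.

If $\K=\mathbb F_2$, then $M(\Gamma,a)$ is orientable, since its first
cohomology group mod $2$ vanishes. In the other cases, every nontrivial
real irreducible representation of $\Gamma$ is of complex type, so the
normal bundle has a complex structure, and $M(\Gamma,a)$ is again
orientable. Its dimension is therefore $2m$. Applied to $\Gamma=T$, this
shows that $F_b$ has Euler characteristic $n_b+1$. For general $\Gamma$,
formula \eqref{count} compares the Euler characteristics of
$M(\Gamma,a)$ and of its $T$-fixed set.
\end{proof}

For the trivial group, \eqref{count} says that $\sum_b(n_b+1)=n+1$.

\begin{corollary}\label{span}
The nodes span $\tdual$ as an affine space.
\end{corollary}

\begin{proof}
Otherwise all the characters $e^b$ agree on some circle
$\Gamma\subset T$. Then \eqref{count} gives $m=n$, and $\Gamma$ acts
trivially on $M$.
\end{proof}

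\subsection{The discrepancy}
Consider the equivariant virtual bundle
\begin{equation}\label{defD}
 \CD=\TM\otimes\C+\C^2-\sum_{i=0}^n
 \left(\CL\otimes\C_{-a_i}+\CL^{-1}\otimes\C_{a_i}\right).
\end{equation}
It has rank zero. In the linear model it vanishes, by the Euler
sequence. Its restriction to $F_a$ is a finite sum
$\sum_w\CD_{a,w}\otimes\C_w$, where $\CD_{a,w}$ is a virtual bundle with
trivial $T$-action.

\begin{definition}
The {\em discrepancy} at the node $a$ is the function
$d_a(w)=\operatorname{rank}\CD_{a,w}$, extended by zero from $\Lambda$
to $\tdual$. For $0\neq w\in\Lambda$, we also set
\[ \kappa_a(w)=-\sum_{j\geq1}d_a(jw).\]
\end{definition}

Let $\tau_a(w)$ be the multiplicity of the weight $w$ in $\TM\otimes\C$
at a point of $F_a$. Put $\nu(b)=n_b+1$ if $b$ is a node, and $\nu(b)=0$
otherwise. Then $d_a$ is even, $d_a(0)=0$, and
\begin{equation}\label{dformula}
 d_a(w)=\tau_a(w)-\nu(a+w)-\nu(a-w)\quad\text{for }w\neq0.
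\end{equation}
Denote by $N_a(w)$ the component containing $F_a$ of the fixed set of
the group $\ker e^w$. Its dimension is $\sum_{j\in\Z}\tau_a(jw)$, and
hence
\begin{equation}\label{kformula}
 \kappa_a(w)=\sum_{b\in a+\Z w}\nu(b)-1-\tfrac12\dim N_a(w).
\end{equation}

\begin{lemma}\label{weights}
Let $a$ be a node, and let $u\in\Lambda$ be primitive.
\begin{enumerate}
\item We have $\kappa_a(qu)=0$ if $q$ is $1$ or a prime power.
\item Let $\Phi^\pm$ be the list in which each integer $m\geq1$ occurs
  $\max(\pm d_a(mu),0)$ times. For every prime $p$, the lists of
  $p$-adic valuations of $\Phi^+$ and $\Phi^-$ coincide up to order.
\item If $w\neq0$ and $\CD_{a,w}\neq0$, then the line $a+\R w$ contains
  at least two nodes. If $d_a(w)\neq0$, then it contains at least three.
\item If $d_a(w)<0$, then $a+w$ or $a-w$ is a node.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\ker e^{qu}$ has $q$ components, so (1) follows from
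\eqref{count} and \eqref{kformula}. It says that $\Phi^+$ and $\Phi^-$
have the same number of entries divisible by $q$, and this is (2).

For (3), let $u$ be parallel to $w$. Form the list $\Phi_{\rm tan}$ in
which $m\geq1$ occurs $\tau_a(mu)$ times, and the list $\Phi_{\rm lin}$
in which it occurs $\nu(a+mu)+\nu(a-mu)$ times. By (2) and
\eqref{dformula}, they have the same $p$-adic valuations for every $p$.
If $a$ is the only node on the line, then both lists are empty, so
neither part of \eqref{defD} contributes to $\CD_{a,w}$. If there are
exactly two nodes, then all entries of $\Phi_{\rm lin}$ are equal to one
integer $m$. Each entry of $\Phi_{\rm tan}$ then has the same valuations
as $m$, so the lists coincide and $d_a(w)=0$.

Statement (4) is clear from \eqref{dformula}.
\end{proof}

For other multiples of $u$ we only have an inequality, which we prove in
\S\ref{sec:positivity}.

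\begin{proposition}\label{positive}
For every node $a$ and every $0\neq w\in\Lambda$, we have
$\kappa_a(w)\geq0$.
\end{proposition}

\begin{example}\label{exotic}
Let $p$ and $q$ be distinct primes. In Petrie's exotic circle actions on
$\PP^3$ \cite{P2}, the weights $1$ and $pq$ of the linear model are
replaced by $p$ and $q$. Thus $d_a(p)=d_a(q)=1$ and $d_a(1)=d_a(pq)=-1$.
This is compatible with Lemma \ref{weights}, and $\kappa_a(pq)=1$.
\end{example}

\subsection{Sums along lines}
Let $\hS$ be the completion of $H^*(BT;\Q)=\Sym(\Lambda\otimes\Q)$. It
is a ring of formal power series, in which we view $e^w$ as the
exponential of $w$. By the Leray--Hirsch theorem, the completed
equivariant cohomology of $M$ is free over $\hS$, with basis
$1,\tx,\dots,\tx^n$. The restriction of $\tx$ to $F_a$ is $a+x$. Hence
there is a polynomial $\Delta\in\hS[X]$ of degree at most $n$ such that
$\ch_T(\CD)=\Delta(\tx)$, and for each node $a$ we have
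\begin{equation}\label{jets}
 \Delta(a+x)\equiv\sum_w\ch(\CD_{a,w})\,e^w\pmod{x^{n_a+1}}.
\end{equation}

\begin{definition}
Let $0\neq u\in\tdual$. A function $\varphi:\tdual\to\Q$ with finite
support is {\em $u$-null} if $\sum_{s\in\R}\varphi(w+su)=0$ for every
$w\in\tdual$.
\end{definition}

\begin{lemma}\label{divisible}
Let $\varphi:\Lambda\to\Q$ have finite support, and let
$0\neq u\in\Lambda$. If $\sum_w\varphi(w)e^w$ is divisible by $u$ in
$\hS$, then $\varphi$ is $u$-null.
\end{lemma}

\begin{proof}
Restrict the series to the hyperplane $u=0$, and use the linear
independence of the exponentials of distinct linear forms.
\end{proof}

\begin{corollary}\label{null}
For distinct nodes $a$ and $b$, the function $d_a-d_b$ is $(b-a)$-null.
\end{corollary}

Indeed, $\Delta(a)=\sum_wd_a(w)e^w$ by \eqref{jets}, and $b-a$ divides
$\Delta(a)-\Delta(b)$.

\section{The discrepancy along a line}
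\label{sec:line}

From now on, the rank of $T$ is at least $4$. The properties of $d_a$
established above involve only differences of nodes. We may therefore
regard the nodes as points of an affine space, and place its origin
wherever it is convenient.

\subsection{Two planes through a line}
We recall the Sylvester--Gallai theorem \cite{BM}: if a finite subset of
a real projective space is not contained in a line, then some line
contains exactly two of its points.

\begin{lemma}\label{splitting}
Let $U$ be a line through two nodes, and place the origin on $U$. There
are two distinct planes $U_1,U_2\supset U$, each containing a node
outside $U$, such that every node in $U_1+U_2$ lies in $U_1\cup U_2$.
\end{lemma}

\begin{proof}
The nodes outside $U$ define a finite subset of the projective space
$\PP(\tdual/U)$. This space has dimension at least $2$, and the subset
spans it by Corollary \ref{span}. Choose a projective line containing
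exactly two points of the subset, and let $U_1$ and $U_2$ be the
corresponding planes.
\end{proof}

\begin{lemma}\label{invert}
With $U,U_1,U_2$ as above, let $u_i\in U_i\setminus U$ for $i=1,2$.
Suppose that $\varphi$ is $u_1$-null and $u_2$-null, and that the part
of its support in $U_1+U_2$ is contained in $U_1\cup U_2$. Then
$\varphi$ vanishes on $U_1+U_2$.
\end{lemma}

\begin{proof}
For $w\in U_2\setminus U$, the line $w+\R u_1$ lies in $U_1+U_2$ and
meets $U_1\cup U_2$ only at $w$. Thus $\varphi(w)=0$. In the same way,
$\varphi$ vanishes on $U_1\setminus U$. Finally, for $w\in U$, the line
$w+\R u_1$ meets $U$ only at $w$, so $\varphi(w)=0$ again.
\end{proof}

\subsection{Homogeneous discrepancies}
In Example \ref{quadric}, the discrepancy at $a$ is obtained by dilating
one fixed pattern by the vector $a$. The next lemma shows that this
cannot happen for a cohomology projective space.

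\begin{lemma}\label{homogeneous}
Place the origin at an arbitrary point, and let $\ell$ be a line through
it which contains a nonzero node. Suppose that a function $f:\R\to\Z$
satisfies
\[ d_b(\rho b)=f(\rho)\]
for all $\rho\in\R$ and all nonzero nodes $b\in\ell$. Then $f=0$.
\end{lemma}

\begin{proof}
The function $f$ is even, has finite support, and vanishes at $0$.
Assume that $f\neq0$. By Lemma \ref{weights} (3), there are two distinct
nonzero nodes $b,b'\in\ell$. If $f(\rho)\neq0$, then $\rho b$ and
$\rho b'$ lie in $\Lambda$, and so does $\rho(b-b')$. As
$0\neq b-b'\in\Lambda$, the number $\rho$ is rational. It also follows
that $b=su$, with $u\in\Lambda$ primitive and $s>0$ rational.

We claim that if $\rho>0$ and $f(\rho)<0$, then $\rho$ is $1$ or $2$.
Suppose that $\rho\neq1$. By Lemma \ref{weights} (4), for every nonzero
node $c\in\ell$, one of the points $(1+\rho)c$ and $(1-\rho)c$ is again
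a nonzero node on $\ell$. Since there are finitely many nodes, iterating
this gives
\[ (1+\rho)^i(1-\rho)^j=1\quad\text{for some }i,j\geq0,\ i+j>0.\]
The rational number $\rho$ is thus a root of an integer polynomial with
leading coefficient $\pm1$, and so it is an integer. For an integer
$\rho\geq2$, the equation forces $i=0$ and $\rho=2$. This proves the
claim.

Let $R^\pm$ be the list in which each $\rho>0$ occurs
$\max(\pm f(\rho),0)$ times. The lists $\Phi^\pm$ of Lemma \ref{weights}
(2) at the node $b$ are $sR^\pm$. Hence $R^+$ and $R^-$ have the same
$p$-adic valuations for every $p$. The entries of $R^-$ are $1$ or $2$.
The entries of $R^+$ therefore have valuation $0$ at all odd primes, and
comparing the valuations at $2$ we find $R^+=R^-$. These two lists have
no common entry, so both are empty, which contradicts $f\neq0$.
\end{proof}

\begin{proposition}\label{line}
If $a$ and $b$ are distinct nodes and $w$ is parallel to $b-a$, then
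$d_a(w)=d_b(w)$.
\end{proposition}

\begin{proof}
Let $U$ be the line through the two nodes, place the origin on it, and
choose $U_1,U_2$ as in Lemma \ref{splitting}. Call a node {\em outer} if
it lies in $(U_1\cup U_2)\setminus U$.

Let $b_1\in U_1$ be outer, and let $w\in(U_1+U_2)\setminus U_1$. The
line $b_1+\R w$ meets $U_1$ only at $b_1$, and meets $U_2$ at most once.
It therefore contains at most two nodes, and $d_{b_1}(w)=0$ by Lemma
\ref{weights} (3). So on $U_1+U_2$ the function $d_{b_1}$ is supported
in $U_1$. Likewise, for an outer node $b_2\in U_2$, the function
$d_{b_2}$ is supported there in $U_2$.

Take $\rho\in\R$ and $u\in U$. The line $\rho b_1+u+\R(b_2-b_1)$ meets
$U_1$ only at $\rho b_1+u$, and meets $U_2$ only at $\rho b_2+u$.
Corollary \ref{null} gives
\[ d_{b_1}(\rho b_1+u)=d_{b_2}(\rho b_2+u).\]
This holds for all choices of $b_1$ and $b_2$. Consequently, there is a
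function $g$ on $\R\times U$ such that
\begin{equation}\label{pattern}
 d_c(\rho c+u)=g(\rho,u)\quad\text{for every outer node }c.
\end{equation}

We show that $g(\rho_0,u_0)=0$ if $\rho_0\neq0$. Put
$o=-u_0/\rho_0\in U$. By \eqref{pattern},
\[ d_c(\rho(c-o))=g(\rho,-\rho o)\]
for all outer nodes $c$, and the right hand side does not depend on $c$.
On the line through $o$ and $b_1$, all nodes other than $o$ are outer.
Lemma \ref{homogeneous}, with origin $o$, shows that $g(\rho,-\rho o)$
vanishes for all $\rho$. For $\rho=\rho_0$, this is our assertion.

Thus $d_{b_1}$ and $d_{b_2}$ coincide on $U_1+U_2$, where they are
supported in $U$. Let $g_0$ be the function equal to $g(0,\cdot)$ on $U$
and to zero elsewhere. Now let $c$ be a node on $U$, and let $\varphi$
be the restriction of $d_c-g_0$ to $U_1+U_2$, extended by zero. By
Corollary \ref{null}, $\varphi$ is $(b_i-c)$-null for $i=1,2$. By Lemma
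\ref{weights} (3), it is supported in $U_1\cup U_2$, because a line
joining $c$ to another node of $U_1+U_2$ lies in $U_1$ or in $U_2$.
Lemma \ref{invert} gives $\varphi=0$. Hence $d_c=g_0$ on $U$, for every
node $c\in U$.
\end{proof}

\section{The discrepancy in a plane}
\label{sec:plane}

\begin{proposition}\label{plane}
The function $d_a$ does not depend on the node $a$.
\end{proposition}

\begin{proof}
Suppose that $d_a(w)\neq d_b(w)$ for some $a,b,w$. By Proposition
\ref{line}, the vectors $w$ and $b-a$ are linearly independent. For the
rest of the proof we consider only nodes in the plane
$a+\R w+\R(b-a)$, and only vectors parallel to this plane. Fix an area
form $[\cdot,\cdot]$ on it, and let
\[ H=\max\bigl\{\,|[v,b-a]|\ ;\ a,b\text{ nodes},\
   d_a(v)\neq d_b(v)\bigr\}>0.\]
We call a triple $(a,b,v)$ {\em extremal} if
\[ |[v,b-a]|=H\quad\text{and}\quad d_a(v)<d_b(v).\]
Extremal triples exist. A line is {\em supporting} if all the nodes lie
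in one of the closed half-planes which it bounds. A node is {\em inner}
on a line if it lies strictly between two other nodes of that line. We
will repeatedly use the following observation: a node which is inner on
$\ell$ lies on no supporting line other than $\ell$.

Let $(a,b,v)$ be extremal. We establish six facts.

\smallskip\noindent
{\bf 1.} {\em The line $a+\R v$ has an inner node.} By the maximality of
$H$, we have $d_a(jv)=d_b(jv)$ for $j\geq2$. Hence
$\kappa_a(v)>\kappa_b(v)$, and $\kappa_b(v)\geq0$ by Proposition
\ref{positive}. So $d_a$ does not vanish identically on $\R v$, and the
line contains three nodes by Lemma \ref{weights} (3).

\smallskip\noindent
{\bf 2.} {\em If $a'\in a+\R v$ and $b'\in b+\R v$ are nodes, then
$(a',b',v)$ is extremal.} This follows from Proposition \ref{line}.

\smallskip\noindent
{\bf 3.} {\em There is an extremal triple $(b,a,v')$ with $v'$ not
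parallel to $v$.} By Corollary \ref{null}, the values of $d_a-d_b$ on
the line $v+\R(b-a)$ add up to zero. The value at $v$ is negative, so
the value at another point $v'$ of this line is positive. We have
$[v',b-a]=[v,b-a]$, and $v'$ is not parallel to $v$ because $v$ and
$b-a$ are independent.

\smallskip\noindent
{\bf 4.} {\em One of the lines $a+\R v$ and $b+\R v$ is supporting.}
Suppose not. Then there are nodes $a'$ and $b'$ such that the values of
the function $[v,\cdot]$ at $a',a,b,b'$ are strictly monotone. Each of
the pairs $(a',b)$, $(a,b')$ and $(a',b')$ spans an area greater than
$H$ with $v$. Therefore $d_b(v)=d_{a'}(v)=d_{b'}(v)=d_a(v)$, which is
false.

\smallskip\noindent
{\bf 5.} {\em The line $a+\R v$ is supporting.} By 1 and 2, we may
assume that $a$ is inner on it. Choose $(b,a,v')$ as in 3, and an inner
node $b'$ of the line $b+\R v'$. Then $(b',a,v')$ is extremal, and 3
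provides an extremal triple $(a,b',v'')$ with $v''$ not parallel to
$v'$. The line $b'+\R v''$ is not supporting, since $b'$ is inner on a
different line. By 4, the line $a+\R v''$ is supporting. As $a$ is inner
on $a+\R v$, these two lines coincide.

\smallskip\noindent
{\bf 6.} {\em The function $d_b$ vanishes on $\R v$.} Otherwise the line
$b+\R v$ has an inner node $b'$, by Lemma \ref{weights} (3). By 2 and 3,
there is an extremal triple $(b',a,v')$ with $v'$ not parallel to $v$.
By 5, the line $b'+\R v'$ is supporting, which is impossible for $b'$.

\smallskip
We can now reach a contradiction. Choose an extremal triple $(a,b,v)$
with $a$ inner on the supporting line $\ell=a+\R v$. Choose $(b,a,v')$
as in 3. The line $\ell'=b+\R v'$ is not parallel to $\ell$, and
contains at least three nodes.

For each node $y\in\ell'$, the triple $(y,a,v')$ is extremal, so there
is an extremal triple $(a,y,v_y)$. By 5, the line $a+\R v_y$ is
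supporting, and hence $v_y$ is parallel to $\ell$. Applying 6 to this
triple, we obtain
\begin{equation}\label{last}
 d_y=0\text{ on }\R v,\qquad d_a(v_y)<d_y(v_y)=0.
\end{equation}
All nodes lie on one side of $\ell$, so we may choose nodes
$y,z\in\ell'$ with $z$ strictly farther from $\ell$ than $y$. Then
\[ |[v_y,z-a]|>|[v_y,y-a]|=H,\]
and therefore $d_z(v_y)=d_a(v_y)<0$. But $d_z$ vanishes on $\R v$, by
\eqref{last} applied to $z$. This contradiction proves the proposition.
\end{proof}

From now on, we write $d$ and $\kappa$ for $d_a$ and $\kappa_a$.

\section{Pontryagin classes and characters: the main result}
\label{sec:main}

So far we have compared only the ranks of the bundles $\CD_{a,w}$. The
following statement takes their Chern characters into account.

\begin{theorem}\label{tangent}
Let a torus $T$ of rank at least $4$ act smoothly and effectively on a
cohomology projective space $M$. Then
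\begin{equation}\label{chtm}
 \ch_T(\TM\otimes\C)=\sum_{i=0}^n\left(e^{\tx-a_i}+e^{a_i-\tx}\right)
 -2+\sum_wd(w)\,e^w.
\end{equation}
\end{theorem}

\begin{proof}
Put $\delta=\sum_wd(w)e^w\in\hS$. We have to show that the polynomial
$\Delta-\delta\in\hS[X]$ is zero. Its degree is at most $n$, the ring
$\hS$ is a domain, and $\sum_a(n_a+1)=n+1$. It is thus enough to prove
that it vanishes to order at least $n_a+1$ at each node $a$.

By Proposition \ref{plane}, it vanishes at every node. Suppose that its
order at $a$ is exactly $j$, with $1\leq j\leq n_a$, and write
\[ \Delta(X)-\delta=(X-a)^jG(X),\qquad G\in\hS[X],\quad G(a)\neq0.\]
According to \eqref{jets}, we have $G(a)=\sum_w\varphi(w)e^w$, where
$\varphi(w)$ is the coefficient of $x^j$ in $\ch(\CD_{a,w})$. For each
node $b\neq a$, we have $G(b)=0$, so $b-a$ divides $G(a)$. By Lemma
\ref{divisible}, the function $\varphi$ is $(b-a)$-null for every such
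$b$.

Place the origin at $a$. By Lemma \ref{weights} (3), the support of
$\varphi$ is contained in the union of the lines joining $a$ to the
other nodes. Let $U$ be one of these lines, and choose $U_1,U_2$ as in
Lemma \ref{splitting}. The part of the support of $\varphi$ in $U_1+U_2$
lies in $U_1\cup U_2$, and each $U_i\setminus U$ contains a node. Lemma
\ref{invert} shows that $\varphi$ vanishes on $U$. Since $U$ was
arbitrary, $\varphi=0$, which contradicts $G(a)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bundle $\CD$ has rank zero, so $\sum_wd(w)=0$. Forgetting the action
in \eqref{chtm}, we obtain
\[ \ch(\TM\otimes\C)=(n+1)(e^x+e^{-x})-2.\]
Hence $p(M)=(1+x^2)^{n+1}$ in rational cohomology. The same holds in
integral cohomology, which has no torsion. This proves the first
statement.

For the second, we use the equivariant index formula
\cite[Chapter 8]{BGV}, which gives the expansion of $\chi_{\CL^k}$ at
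the identity:
\begin{equation}\label{index}
 \chi_{\CL^k}=\int_M e^{k\tx+\sum_i(\tx-a_i)/2}\,\hat A_T(M)\in\hS.
\end{equation}
The class $\hat A_T(M)$ is multiplicative, and is determined by
$\ch_T(\TM\otimes\C)$. By \eqref{chtm}, it equals
\[ \psi\cdot\prod_{i=0}^n\frac{\tx-a_i}{2\sinh((\tx-a_i)/2)},\qquad
 \psi=\prod_u\prod_{m\geq1}\left(\frac{mu}{2\sinh(mu/2)}\right)^{d(mu)},\]
where $u$ runs over the primitive vectors of $\Lambda$, up to sign.

The class $\prod_i(\tx-a_i)$ restricts to zero on every $F_a$. Writing
it as a polynomial of degree at most $n$ in $\tx$, and counting zeros as
in the previous proof, we see that it vanishes. Moreover, $\int_M\tx^j$
is $0$ for $j<n$ and $1$ for $j=n$. The integral of a power series in
$\tx$ is therefore the same on $M$ as on the linear model with the same
nodes. Comparing \eqref{index} for the two manifolds, we find
$\chi_{\CL^k}=\psi\cdot h_k$ for $k\geq0$.

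It remains to identify $\psi$. By Lemma \ref{weights} (2), we have
$\prod_m(mu)^{d(mu)}=1$ for each $u$. Let $C_j$ be the $j$th cyclotomic
polynomial, and let $c_j$ be its degree. Then
$2\sinh(mu/2)=\prod_{j|m}e^{-c_ju/2}C_j(e^u)$, and so
\begin{equation}\label{psi}
 \psi=\prod_u\prod_{j\geq1}\left(e^{-c_ju/2}\,C_j(e^u)\right)^{\kappa(ju)}.
\end{equation}
The exponents are nonnegative by Proposition \ref{positive}. By Lemma
\ref{weights} (1), they vanish unless $j$ has two distinct prime
factors, and in that case $c_j$ is even and $C_j(1)=1$. Thus
$\psi\in R(T)$ and $\psi(1)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symmetry}]
Apply Theorem \ref{main} to a maximal torus of the group. This bounds
the rank by $3$, and a compact Lie group of rank at most $3$ has
dimension at most $21$.

An effective torus acts faithfully on the tangent space at a fixed
point, so its rank is at most $n$. There are thus no exceptions for
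$n\leq3$. For $n\geq4$, surgery theory shows that only finitely many
diffeomorphism types of manifolds homotopy equivalent to $\PP^n$ have a
given Pontryagin class (see \cite[\S14C]{Wall} and \cite{DW}).
\end{proof}

\section{The dimension of an isotropy submanifold}
\label{sec:positivity}

Here we prove Proposition \ref{positive}. The argument is valid in any
rank, and uses nothing from \S\S\ref{sec:line}--\ref{sec:main}.

\begin{proof}[Proof of Proposition \ref{positive}]
Let $\Gamma=\ker e^w$ and $N=N_a(w)$. By \eqref{kformula}, we must show
that
\begin{equation}\label{dimbound}
 \tfrac12\dim N\leq\sum_{b\in a+\Z w}\nu(b)-1.
\end{equation}

We first check that $N$ is orientable. Let $\Gamma_2\subset\Gamma$ be
the preimage of the Sylow $2$-subgroup of the group of components of
$\Gamma$. The manifold $M(\Gamma_2,a)$ is orientable by Proposition
\ref{smith}. The group $\Gamma/\Gamma_2$, of odd order, acts on it, and
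$N$ is a component of the fixed set. The normal bundle of $N$ in
$M(\Gamma_2,a)$ therefore has a complex structure, and $N$ is
orientable.

The manifold $N$ is $T$-invariant. Since it is connected, $\Gamma$ acts
on all fibers of $\CL|_N$ by the same character. So each fixed component
$F_b$ contained in $N$ has $b\in a+\Z w$. Consider the equivariant class
\[ \eta=(\tx-a)^{n_a}\prod_{b\in a+\Z w,\ b\neq a}(\tx-b)^{\nu(b)}.\]
Its degree is twice the right hand side of \eqref{dimbound}. It
restricts to zero on every fixed component of $N$ other than $F_a$, and
to $x^{n_a}\prod_b(a-b)^{\nu(b)}$ on $F_a$. The localization formula
\cite{AB,BV} gives
\[ \int_N\eta=\pm\,\frac{\prod_b(a-b)^{\nu(b)}}{w_1\cdots w_s}
   \int_{F_a}x^{n_a},\]
where $w_1,\dots,w_s$ are the weights of the normal bundle of $F_a$ in
$N$. This is nonzero by Proposition \ref{smith}. Hence the degree of
$\eta$ is at least $\dim N$, which is \eqref{dimbound}.
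\end{proof}

\section{List of notations}
\label{sec:notation}

\begin{itemize}
\item $M$ -- cohomology projective space of dimension $2n$; $x$ --
  generator of $H^2(M;\Z)$; $\CL$ -- line bundle with Chern class $x$
  and equivariant Chern class $\tx$.
\item $T$ -- torus with weight lattice $\Lambda\subset\tdual$; $\hS$ --
  completion of $H^*(BT;\Q)$.
\item $F_a$ -- fixed component with node $a$, of dimension $2n_a$;
  $\nu(a)=n_a+1$; $[a_0,\dots,a_n]$ -- the nodes with these
  multiplicities.
\item $M(\Gamma,a)$, $N_a(w)$ -- fixed sets of subgroups (Proposition
  \ref{smith} and \eqref{kformula}).
\item $\CD$ -- difference between the complexified tangent bundle and
  its linear model \eqref{defD}; $\CD_{a,w}$ -- its component of weight
  $w$ over $F_a$; $\Delta$ -- the polynomial representing $\ch_T(\CD)$.
\item $\tau_a$ -- multiplicities of the tangent weights; $d_a$ --
  discrepancy; $\kappa_a(w)=-\sum_{j\geq1}d_a(jw)$.
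\item $U_1,U_2$ -- the two planes through a line $U$ (Lemma
  \ref{splitting}).
\item $\chi_{\CL^k}$ -- character of $Q(M,\CL^k)$; $h_k$ -- the same
  character for the linear model; $\psi$ -- their ratio \eqref{psi}.
\end{itemize}

\end{document}
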